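# Universality of loop-erased random walk in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider Markov chains in $\mathbb R^3$ that converge to Brownian motion. Suppose that two independent walks intersect with probability bounded below at every macroscopic scale. We prove that the loop erasures then converge, as curves, to the same limit as on $\mathbb Z^3$, and that so do any finitely many branches of the associated spanning tree. For the latter conclusion the intersection condition is also necessary. We deduce quenched convergence on every supercritical bond percolation cluster of $\mathbb Z^3$ and on the Poisson–Delaunay graph, as conjectured by Kozma. The proof uses chronological loop attachment to compare two unrelated graphs.

## 1. Introduction

### Previous results

In the plane, loop-erased random walk (LERW) converges to SLE$_2$ (Lawler, Schramm and Werner [LSW]). Yadin and Yehudayoff [YY] extended this to irreducible planar graphs on which the walk converges to Brownian motion.

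In three dimensions, Kozma [K] proved that LERW on $2^{-n}\mathbb Z^3$ converges in the Hausdorff metric. His method compares graphs that can be glued together, are roughly isometric to $\mathbb R^3$, and satisfy quantitative hitting estimates. He noted that this excludes supercritical percolation clusters and Poisson–Delaunay triangulations, and conjectured that his results extend to them [K, §1.2].

On $\mathbb Z^3$, the limit is known to be a simple curve [SS], convergence holds in the natural parametrization [LS, HLS], and scaling limits of the spanning tree have been studied [ACHS]. Recently Cai, Li and Shiraishi [CLS], using Cai's Green function test [C], characterized the limit by its loop-soup decoration. Their convergence proof is for $\mathbb Z^3$ and uses lattice estimates. They note that the characterization offers a route to universality, and announce work with Croydon on the spanning tree in Schramm's topology. To my knowledge that work has not appeared, and Kozma's conjecture has remained open in three dimensions.

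### New results

A *sequence of chains* consists of Markov chains $X^n$ on locally finite sets $V_n\subset\mathbb R^3$ such that, in each bounded region, $V_n$ becomes dense and the maximal step length tends to $0$. Reversibility is not assumed. Paths converge in the uniform metric modulo reparametrization, after linear interpolation. Intersections of discrete paths always refer to common vertices. We write $W$ for Brownian motion.

The sequence is *admissible* if the following two conditions hold.

**(A)** If $x_n\to x$ and $B$ is an open ball containing $x$, then $X^n$, started at $x_n$ and stopped on leaving $B$, converges in law to $W$, started at $x$ and stopped on leaving $B$.

**(B)** There are $c>0$ and $K>1$ such that, for every $r>0$ and all bounded sequences $x_n,y_n\in V_n$ with $|x_n-y_n|\le r$,
$$\liminf_n\ \mathbb P\big(\text{independent walks from }x_n,y_n\text{ intersect before leaving }B(x_n,Kr)\big)\ge c .$$

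Uniformly bounded sets $D_n\subset V_n$ *approximate* a bounded open set $D$ if:

**(D1)** for each compact $E\subset D$, eventually $V_n\cap E\subset D_n$;

**(D2)** if $x_n\to x\notin D$ and $r>0$, the walk from $x_n$ leaves $D_n$ before leaving $B(x,r)$ with probability tending to $1$.

By compactness, these sequential conditions hold locally uniformly in the starting points. Under (A), the sets $V_n\cap D$ approximate $D$ whenever $D$ satisfies the exterior cone condition.

**Theorem 1.** *Consider an admissible sequence, and let $D_n$ approximate $D$.*

*(a) If $o_n\to o\in D$, the loop erasure of the walk from $o_n$, stopped on leaving $D_n$, converges in law to a simple curve. Its law $\mathsf L(D,o)$ depends only on $D$ and $o$.*

*(b) Let $o^j_n\to o^j$, where $o^1,\dots,o^k\in D$ are distinct. Let $\gamma^j_n$ be the branches of Wilson's algorithm: $\gamma_n^j$ is a LERW from $o^j_n$ stopped on leaving $D_n\setminus\bigcup_{i<j}\gamma^i_n$. These branches converge jointly. In the limit, given the earlier branches, $\gamma^j$ has law $\mathsf L(D\setminus\bigcup_{i<j}\gamma^i,o^j)$.*

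*Conversely, suppose that a sequence of chains satisfies (A) and the conclusion of (b) for $k=2$, all balls $D$ and $D_n=V_n\cap D$. Then it satisfies (B).*

Simple random walk on $n^{-1}\mathbb Z^3$ is admissible, by Donsker's theorem and the classical intersection estimate. So $\mathsf L$ is Kozma's limit.

**Theorem 2 (Kozma's conjecture).** *Consider random walk on one of the following:*

1. *the infinite cluster of bond percolation on $\mathbb Z^3$, for any $p>p_c$;*
2. *more generally, the infinite cluster of i.i.d. conductances $\mathsf c\ge0$ on $\mathbb Z^3$ with $\mathbb P(\mathsf c>0)>p_c$ and $\mathbb E\mathsf c<\infty$;*
3. *the Delaunay graph of a homogeneous Poisson process in $\mathbb R^3$.*

*For almost every environment the following holds. For every vertex $x$ and every bounded open $D\ni0$ satisfying the exterior cone condition, the LERW from $x$, stopped on leaving $nD$ and scaled by $1/n$, converges in law to $\mathsf L(D,0)$.*

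*Moreover, the quenched law of the rescaled Wilson branches from the vertices nearest to $no^1,\dots,no^k$ converges in probability to the limit in Theorem 1(b).*

Theorem 11 treats general ergodic networks. We do not address the natural parametrization or Schramm's topology.

### Method

Berestycki and Sauzedde [BS] rebuild planar Brownian motion by attaching the loops of a loop soup chronologically to SLE$_2$. Their key idea is to carry the discrete identity "walk = LERW + loops" from one model to another as an identity of *ordered paths*, by matching finitely many macroscopic pieces. Their continuity theorem is planar, and we do not use it.

We apply the idea to two discrete models. Under chronological attachment, each crossing that the walk makes away from its loop erasure is a crossing made by a single attached loop. We can therefore imitate an arbitrary obstacle in one graph by marking crossings in the other (Proposition 9). This needs no convergence of loop soups. Cai's probes [C] then identify the limit.

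The other main input is a Beurling-type estimate derived from (A) and (B) alone (Proposition 7). No earlier result on the three-dimensional scaling limit is used in the proofs.

## 2. Three facts about finite chains

Let $U$ be a finite set which a chain with kernel $p$ leaves almost surely, at time $\tau_U$. Let $G_U$ be its Green function, extended by zero, and let $p(\omega)$ be the product of the transition probabilities along a path $\omega$.

The loop measure $m_U$ gives mass $p(\omega)/|\omega|$ to each rooted loop in $U$ and then forgets the root. If each loop of some class has exactly $k$ distinguished times, specified independently of the root, then
$$m_U(\text{class})=\frac1k\sum_{\omega\text{ in the class, rooted at a distinguished time}}p(\omega).\tag{1}$$
In particular, the loops through $x$ have mass $\log G_U(x,x)$. For $A,F\subset U$ define the symmetric kernel
$$\kappa_U(A,F)=\mathbf 1_{A\cap F=\emptyset}\exp\big(-m_U(\text{loops meeting both }A\text{ and }F)\big).$$

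**Lemma 3** (chronological attachment; see [LW], [LL, Ch. 9], [BS]). *Let $\gamma=\mathrm{LE}(X[0,\tau_U])$. Take an independent Poisson process of loops with intensity $m_U$. Assign each loop meeting $\gamma$ to the first vertex of $\gamma$ that it contains, and root it at a uniformly chosen visit to that vertex. Follow $\gamma$, inserting the assigned loops at each vertex in uniform random order. The resulting path has the law of $X[0,\tau_U]$.*

*Proof.* Given $\gamma$, the walk is obtained by inserting at each $\gamma_j\in U$ an independent loop $\omega$ in $U_j=U\setminus\{\gamma_0,\dots,\gamma_{j-1}\}$, with law $p(\omega)/G_{U_j}(\gamma_j,\gamma_j)$.

The Poisson loops assigned to $\gamma_j$ are those in $U_j$ through $\gamma_j$. These families are independent for different $j$. By (1), their concatenation equals a given $\omega$ having $k$ returns with probability
$$\frac{p(\omega)}{G_{U_j}(\gamma_j,\gamma_j)}\sum_{l}\frac1{l!}\sum_{k_1+\dots+k_l=k}\frac1{k_1\cdots k_l}.$$
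The double sum is the coefficient of $t^k$ in $\exp(-\log(1-t))$, which is $1$. ∎

Consequently, for $F\subset U$,
$$\mathbb P(X[0,\tau_U]\cap F=\emptyset)=\mathbb E\,\kappa_U(\gamma\cap U,F).\tag{2}$$

The next lemma is a form of Cai's entangled multipath identity [C]. We give a short proof.

**Lemma 4** (probes). *For $y_1,\dots,y_k\in U$ there is a random set $A\subset U$ such that, for all $F\subset U$,*
$$\mathbb E\,\kappa_U(A,F)=\prod_i\mathbb P_{y_i}(X[0,\tau_U]\cap F=\emptyset).$$

*Proof.* Let $\mathcal C_U$ be the convex cone generated by the functions $\kappa_U(A,\cdot)$. It is finitely generated, hence closed. We show by induction on $|U|$ that it contains every product $F\mapsto\prod_iG_{U\setminus F}(a_i,b_i)$. The empty product is $\kappa_U(\emptyset,\cdot)$.

For a nonempty product we may assume $x:=a_1\in U$. Put $U'=U\setminus\{x\}$. The product vanishes if $x\in F$. Otherwise, cut the first path at its last visit to $x$, and the other paths at all their visits to $x$. This writes the product as $G_{U\setminus F}(x,x)$ times a convergent series in the entries of $G_{U'\setminus F}$, with nonnegative coefficients independent of $F$. By induction the series lies in $\mathcal C_{U'}$. The induction is completed by the identity
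$$\frac{G_{U\setminus F}(x,x)}{G_U(x,x)}\,\kappa_{U'}(A,F)=\kappa_U(A\cup\{x\},F)\qquad(A,F\subset U').$$

Each avoidance probability equals $\sum_bG_{U\setminus F}(y_i,b)\,p(b,U^c)$, so their product lies in $\mathcal C_U$. Taking $F=\emptyset$ shows that its coefficients sum to $1$. ∎

Write $L_t=\mathrm{LE}(X[0,t])$. Let $Z(s,t)$ be the longest common initial segment of $L_s,\dots,L_t$. It increases with $s$, and equals $L_m$ for some $m\in[s,t]$. If $L_s=(v_0,\dots,v_l)$, then $Z(s,t)=(v_0,\dots,v_I)$, where $I$ is the least index with $v_I\in X[s,t]$.

The next proof compares two continuations of the walk, an idea of Lyons, Peres and Schramm [LPS].

**Lemma 5.** *Condition on $X$ up to a stopping time $\sigma_0$ with $X_{\sigma_0}\in U$. Let $\sigma_2$ be the next exit time from $U$, and let $\sigma_1\in[\sigma_0,\sigma_2]$ be a stopping time. Let $Y$ be an independent walk with initial law $\theta$, and put*
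$$\pi=\mathbb P\big(X[\sigma_0,\sigma_1]\cap Y[0,\tau_U)\ne\emptyset\big).$$
*Given $X$, let $h(v)$ be the probability that a fresh walk from $v$, stopped on leaving $U$, meets $Z(\sigma_1,\sigma_2)$. Then for every $u>0$,*
$$\mathbb P\big(\theta(h)\le u^2\big)\le1-\pi+2u .$$

*Proof.* Given $Y$, the first time $T\ge\sigma_0$ at which $X$ visits $Y[0,\tau_U)$ is a stopping time for $X$. On $\{T\le\sigma_1\}$, let $I$ be the least index of a vertex of $L_T$ visited by $X[T,\sigma_2]$. Let $\Psi$ be the conditional distribution function of $I$ given $Y$ and $X[0,T]$.

The corresponding index for a fresh walk from $X_T$ has the same distribution function. Since $Z(T,\sigma_2)\subset Z(\sigma_1,\sigma_2)$, we get $h(X_T)\ge\Psi(I)$. The conditional probability that $\Psi(I)\le u$ is at most $u$. Hence $Y$ visits $\{h>u\}$ before $\tau_U$ with probability at least $\pi-u$.

Given $X$, the probability of such a visit is at most $\theta(h)/u$, by the strong Markov property. Thus $\pi-u\le\mathbb P(\theta(h)>u^2)+u$. ∎

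## 3. Harnack inequality, hittability and simplicity

Fix an admissible sequence, an approximation $D_n$ of $D$, and $o_n\to o\in D$. Write $\tau_n=\tau_{D_n}$ and $\gamma_n=L_{\tau_n}$. By (A), for large $n$ the chain leaves any given bounded set almost surely.

We will repeatedly use that $X^n[0,\tau_n]$ converges in law to $W[0,\tau_D]$. Indeed, by (D1) the walk stays in $D_n$ until it comes within a fixed small distance of $D^c$. By (D2) it then leaves $D_n$ nearby with high probability.

**Lemma 6.** *(i) The constant $c$ in (B) can be taken arbitrarily close to $1$ by enlarging $K$.*

*(ii) Let $O$ be open and connected, let $E\subset O$ be compact with nonempty interior, and let $\lambda$ be a classical Harnack constant for $(E,O)$. Then*
$$\max_{V_n\cap E}f\le\lambda\min_{V_n\cap E}f+o(1),$$
*uniformly over $f:V_n\to[0,1]$ that are harmonic for $X^n$ in $O$.*

*Proof.* (i) If an attempt to intersect fails, the two stopped walks are within $3Kr$ of each other. Try again at that scale, and repeat a bounded number of times.

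(ii) Choose $K$ so that $c>0.9$, and let $|x-y|\le r$. Apply Lemma 5 in $B(x,Kr)$ with $\sigma_0=0$, $\sigma_1=\sigma_2$ and $u=0.1$. For large $n$, the walk from $y$ meets the LERW from $x$ with probability at least $0.007$.

By Wilson's theorem [W], the law of the forest produced by his algorithm does not depend on the order of the starting points. Starting with $x$ and then $y$ therefore couples the two exit distributions so that they agree with probability at least $0.007$. Hence, for large $n$,
$$\operatorname{osc}_{B(z,r/2)}f\le0.993\,\operatorname{osc}_{B(z,(K+1)r)}f$$
whenever $f$ is harmonic in the larger ball.

Iterating shows that any sequence $f_n$ as in the statement is asymptotically equicontinuous in $O$. Its subsequential limits have the mean value property by (A), so they are harmonic. Apply the classical Harnack inequality to these limits. ∎

For a vertex set $L$, put
$$\xi_n(L;r,\varepsilon)=\sup_{y\in V_n:\ \operatorname{dist}(y,L)\le\varepsilon}\mathbb P_y\big(\text{the walk avoids }L\text{ until it leaves }B(y,r)\big).$$
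The multiscale scheme in the next proof follows [K, SS]. Lemma 5 replaces the estimate at a single scale.

**Proposition 7.** *For all $r,\eta>0$ there is $\varepsilon>0$ such that*
$$\limsup_n\mathbb P\big(\exists t\le\tau_n:\ \operatorname{diam}L_t\ge r,\ \xi_n(L_t;r,\varepsilon)>\eta\big)\le\eta .$$

*Proof.* Fix $z\in\mathbb R^3$ and an integer $J\ge6$. For $1\le j\le J$ let $R_j=8^{-j-1}r$ and $U_j=\{R_j<|v-z|<7R_j\}$.

A *passage* of $U_j$ begins at a time $\sigma_0$ when the walk, not already in such a passage, is in $\{2R_j<|v-z|<6R_j\}$. It ends at the next exit time $\sigma_2$ from $U_j$. Passages occupy disjoint time intervals. Let $\sigma_1$ be the first exit from $B(X_{\sigma_0},R_j/3)$ after $\sigma_0$.

Call a passage *$b$-good* if $\sigma_0>0$ and, from every vertex of the middle shell $\{3.5R_j\le|v-z|\le4.5R_j\}$, a fresh walk stopped on leaving $U_j$ meets $Z(\sigma_1,\sigma_2)$ with probability at least $b$.

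*Step 1: passages are usually good.* We claim that for each $\alpha\in(0,1)$ there is $b>0$, independent of $z,j,J$, with the following property. For large $n$, a passage with $\sigma_0>0$ is $b$-good with conditional probability at least $1-\alpha$, given the past at $\sigma_0$.

Choose $K$ so that (B) holds with $c>1-\alpha/3$. Let $B=B(X_{\sigma_0},R_j/(3K))$. Its centre is within $o(1)$ of the sphere about $z$ of radius $2R_j$ or $6R_j$. Fix a vertex $y_0$ in the middle shell. By (A) and Brownian scaling, the walk from $y_0$ hits $B$ before leaving $U_j$ with probability at least some $c_1(K)>0$. Let $\theta$ be the conditional hitting distribution.

Lemma 5 with $u=\alpha/3$ gives $\theta(h)>u^2$ with probability at least $1-\alpha$. Let $T_B$ be the hitting time of $B$ and put
$$\tilde h(v)=\mathbb E_v\big[h(Y_{T_B});\,T_B<\tau_{U_j}\big]\le h(v).$$
This function is harmonic in $\{3R_j<|v-z|<5R_j\}$, and $\tilde h(y_0)\ge c_1\theta(h)$. Lemma 6(ii), whose constant is scale invariant, proves the claim.

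*Step 2: there are few passages.* The function $f(v)=|v-z|^{-1/2}$ is strictly superharmonic. By scaling and compactness, each Brownian passage multiplies the expectation of $f(W)$ by at most an absolute constant $\beta<1$. Between passages $f(W)$ is a supermartingale. The values of $f$ at possible starting points of passages differ by a factor at most $8^{J/2}$. So $W$ makes more than $m$ passages with probability at most $8^{J/2}\beta^m$.

By (A), there is an absolute integer $M$ such that, for large $n$, the walk begins more than $MJ$ passages by time $\tau_n$ with probability at most $8^{-4J}$.

*Step 3: conclusion.* Choose $\alpha$ with $2^M\alpha^{1/3}\le8^{-4}$, and take $b$ from Step 1. Ignore a possible passage at time $0$. The probability that at least $J/3$ of the first $MJ$ passages are not $b$-good is then at most $2^{MJ}\alpha^{J/3}\le8^{-4J}$. So, outside an event of probability $2\cdot8^{-4J}$, there are at least $J/2$ annuli in which every passage begun by time $\tau_n$ is good.

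Put $\varepsilon=R_J/4$. A union bound makes this true for all $z$ in an $\varepsilon$-net of a large fixed ball, outside an event of probability $C8^{-J}$, with $C$ independent of $J$.

Suppose now that $\operatorname{diam}L_t\ge r$ and $\operatorname{dist}(y,L_t)\le\varepsilon$. Take a net point $z$ within $\varepsilon$ of $y$. For each $j$, the path $L_t$ has a vertex in the middle shell of $U_j$. Let $s\le t$ be the last visit to that vertex. Then $L_s$ is an initial segment of $L_t$. If all passages of $U_j$ are good, then $s\in(\sigma_1,\sigma_2)$ for a good passage, and so
$$Z(\sigma_1,\sigma_2)\subset L_s\subset L_t .$$
A walk from $y$ visits every middle shell before leaving $B(y,r)$. It therefore avoids $L_t$ with probability at most $(1-b)^{J/2}$. Take $J$ large. ∎

**Corollary 8.** *(i) The curves $\gamma_n$ are tight. Every subsequential limit $\gamma$ is simple and meets $D^c$ only at its endpoint.*

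*(ii) Every subsequence has a further subsequence that can be realized on one probability space so that, almost surely, $\gamma_n\to\gamma$ and $D_n\setminus\gamma_n$ approximates $D\setminus\gamma$. The same holds for finitely many Wilson branches that converge jointly to nonconstant curves.*

*Proof.* (i) The vertices of $\gamma_n$ form a subsequence of the walk. So for each $r$ the number of disjoint segments of $\gamma_n$ of diameter at least $r$ is tight. This gives tightness of the curves [AB]. In a joint limit $\gamma\subset W[0,\tau_D]$, which gives the claim about $D^c$.

For simplicity we adapt Schramm's quasi-loop argument [S]. Write $\gamma_n=(v_0,v_1,\dots)$. It suffices to show, for each $r$, that the following event is unlikely when $\varepsilon$ is small and $n$ is large: there are $i<l<j$ with
$$|v_i-v_j|\le\varepsilon,\qquad|v_l-v_i|\ge r/2 .$$
By (D2), we can fix $r'<r/20$ so that the walk is unlikely to come within $3r'$ of $D^c$ and afterwards cover a set of diameter $r/2$ before $\tau_n$. Taking $\varepsilon<r'$, we may thus assume $\operatorname{dist}(v_j,D^c)\ge2r'$.

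Let $S_0=0$, and let $S_{k+1}$ be the first exit from $B(X_{S_k},r/10)$ after $S_k$. For a large constant $N$, with high probability $S_N>\tau_n$. Put $Z_k=Z(S_k,S_{k+1})$. Let $T_k$ be the first time from $S_{k+1}$ onwards at which the walk is within $\varepsilon$ of $Z_k$ and at distance at least $2r'$ from $D^c$.

On the event above, let $t_m$ be the last visit to $v_m$ up to time $\tau_n$, and choose $k$ with $S_k\le t_l<S_{k+1}$. Then $t_i<S_k$ and $t_j\ge S_{k+1}$. The path $Z_k$ is contained in $(v_0,\dots,v_l)$ and contains every $v_m$ with $t_m\le S_k$. In particular it contains $v_i$ and a vertex within $r/5+o(1)$ of $v_l$, so its diameter exceeds $r'$. Also $T_k\le t_j$, and after $T_k$ the walk leaves $B(X_{T_k},r')$ without meeting $Z_k$.

Each $Z_k$ is some $L_s$. By Proposition 7 and the strong Markov property at $T_k$, the probability that this happens for some $k<N$ is at most $(N+1)\eta+o(1)$. Here $\eta$ is arbitrarily small if $\varepsilon$ is small.

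(ii) Apply Skorokhod's representation to the curves together with the variables $\xi_n(\gamma_n;r,\varepsilon)\in[0,1]$, for rational $r,\varepsilon$. Their limits are monotone in $\varepsilon$. By Proposition 7 they tend to $0$ as $\varepsilon\downarrow0$, in probability and hence almost surely. This gives (D2) at points of $\gamma$. The remaining requirements are inherited from $D_n$.

Each Wilson branch is of the form $L_t$ for its own walk, so the same argument applies to it. ∎

## 4. Comparing two graphs

Take a second admissible sequence, written with primes, with $D'_n$ approximating the same $D$ and $o_n'\to o$. Below, $X$ and $X'$ denote the two walks stopped on leaving $D_n$ and $D'_n$. For $\varepsilon>0$ put
$$F_n=\{v\in D_n:\operatorname{dist}(v,\gamma'_n)\le\varepsilon\}.$$
The following proposition shows that (2) survives as an inequality when the LERW is taken from the other graph.

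**Proposition 9.** *For every $\varepsilon>0$,*
$$\limsup_n\ \max_{A\subset D_n}\Big[\mathbb E\,\kappa_{D_n}(A,F_n)-\mathbb P(X\cap A=\emptyset)\Big]\le0 .$$

*Proof.* It suffices to consider nonempty sets $A_n\subset D_n$ converging in the Hausdorff metric to a compact set $A$. Call $\gamma'_n$ *far* if $\operatorname{dist}(\gamma'_n,A)\ge0.9\varepsilon$. For large $n$, the kernel $\kappa_{D_n}(A_n,F_n)$ vanishes unless $\gamma'_n$ is far. We may therefore assume $\operatorname{dist}(o,A)\ge0.9\varepsilon$. Fix $\eta>0$.

*Step 1: legs and cells.* Call a ball generic if its boundary has zero harmonic measure from every point of $D$. For a given centre, all but countably many radii are generic. The balls chosen in this step are generic.

Let $C_0$ be a finite union of closed balls of radii less than $\varepsilon/10$, with distinct centres in $A$, whose interior contains $A$. Let $C_1$ be the complement of the union of concentric open balls with radii in $(\varepsilon/5,\varepsilon/4)$.

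Also cover a bounded region containing all the paths by finitely many closed balls of radii less than $\varepsilon/4$. Let $H$ be the union of those that meet $\gamma'_n$. If $\gamma_n'$ is far, then
$$\gamma'_n\subset H\subset C_1,\qquad\operatorname{dist}(H,\partial C_1)\ge\varepsilon/10,\qquad H\cap D_n\subset F_n .\tag{3}$$
There are only finitely many such sets $H$. We regard $H$ as fixed until Step 5.

Cut each walk into *legs*. An *outer* leg runs until it hits $C_0$, and the following *inner* leg runs until it hits $C_1$. A leg interrupted by exit from the domain ends at a symbol $\dagger$. The first leg is outer. A loop meeting both $C_0$ and $C_1$ is cut cyclically in the same way.

Choose $k_0$ and $\rho<\min(\varepsilon/10,\operatorname{dist}(A,\partial C_0))$ so that, with probability greater than $1-\eta$, the path $W[0,\tau_D]$ has at most $k_0$ inner legs and no leg starting within $2\rho$ of $D^c$. Choose $\lambda>1$ with $\lambda^{8k_0}\le1+\eta$.

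Partition space into cubes of side $\delta<\rho/10$. A *cell* is such a cube which lies at distance at least $\rho$ from $D^c$ and whose closure meets $\partial C_0$ (an inner cell) or $\partial C_1$ (an outer cell). Legs started in a cell have that cell's type. A walk or loop is *tame* if it has at most $k_0$ inner legs and all its legs start in cells, except the first leg of a walk.

Almost surely, Brownian legs end neither on the faces of the cubes nor on the intersection of two of the chosen spheres, unless they end at $\dagger$. This is because circles are polar. By genericity, Brownian motion does not exit $D$ on a chosen sphere. It also crosses any sphere immediately on hitting it. Hence the number of legs, the cubes in which they end, and whether they meet $H$, converge in law for both chains to the same Brownian quantities. In particular $X'$ is tame with probability at least $1-\eta-o(1)$.

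*Step 2: marks.* In both chains, mark an outer leg if it meets $H$. In the first chain, mark an inner leg if it meets $A_n$. Let $T(x;y,s)$ be the probability that a leg of the first chain from $x$ ends at $y$ with mark $s\in\{0,1\}$.

For each cell $a$ choose $x_a\in V_n$ and $x'_a\in V'_n$ tending to its centre. For $b$ a cell or $\dagger$, put
$$M(a;b,s)=\sum_{y\in b}T(x_a;y,s).$$
In the second chain, mark inner legs artificially. A leg from the cell $a$ to $b$ is marked independently with probability
$$\frac{M(a;b,1)}{M(a;b,0)+M(a;b,1)},$$
where $0/0=0$. Other inner legs are unmarked. For a path or loop $\omega$ of the second chain, let $w(\omega)$ be the probability that none of its inner legs is marked. It is a product over the inner legs of $\omega$.

Define $T'$ and $M'$ for the second chain accordingly. By construction and Step 1, $M'=M+o(1)$ entrywise.

Fix a cell, together with its marking rule. The probability of any set $E$ of outcomes $(y,s)$ is a harmonic function of the starting point in the ball of radius $\rho/2$ about the cell's centre. By Lemma 6(ii), we can fix $\delta$ so small that
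$$T(x;E)\le\lambda\,T(\tilde x;E)+o(1),\qquad T'(x;E)\le\lambda\,T'(\tilde x;E)+o(1),\tag{4}$$
uniformly over $E$ and over vertices $x,\tilde x$ of the relevant chain in a common cell.

*Step 3: comparing the walks.* A tame walk has finitely many possible sequences of cells and marks, and at most $2k_0$ legs after the first. Apply (4) to each of these legs in both chains, and sum over the sequences with no marked inner leg. This gives
$$\mathbb P(X\cap A_n=\emptyset)\ge\lambda^{-4k_0}\,\mathbb E[w(X');X'\text{ tame}]-o(1).\tag{5}$$

*Step 4: comparing the loops.* Consider words $\mathbf a=(a_1,s_1,\dots,a_{2k},s_{2k})$ with $k\le k_0$. Their cells are alternately inner and outer, starting with an inner one, and at least one inner mark and one outer mark equal $1$. With cyclic indices, put
$$M(\mathbf a)=\prod_{i=1}^{2k}M(a_i;a_{i+1},s_i),\qquad\Lambda=\sum_{\mathbf a}\frac{M(\mathbf a)}k .$$
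By (1), the mass of tame loops meeting both $A_n$ and $H$ is the same sum with $M(\mathbf a)$ replaced by
$$\sum_{x_1\in a_1,\dots,x_{2k}\in a_{2k}}\ \prod_{i=1}^{2k}T(x_i;x_{i+1},s_i).\tag{6}$$

For $x\in a$, let $E_x$ be the set of outcomes at which $T(x;\cdot)<\lambda^{-2}T(x_a;\cdot)$. By (4),
$$T(x_a;E_x)\le\lambda^{-1}T(x_a;E_x)+o(1),$$
so $T(x_a;E_x)=o(1)$ uniformly in $x$.

In (6), keep only the terms with $(x_{i+1},s_i)\notin E_{x_i}$ for all $i$. Each of them is at least $\lambda^{-4k}\prod_iT(x_{a_i};x_{i+1},s_i)$. Summed over all $(x_i)$, these last products give $M(\mathbf a)$. The terms violating the $i$-th condition contribute $o(1)$, as one sees by summing first over $x_{i+1}$, which occurs in only one factor. Therefore
$$m_{D_n}(\text{loops meeting }A_n\text{ and }H)\ge\lambda^{-4k_0}\Lambda-o(1).\tag{7}$$

In the second chain, call an inner leg from $x\in a$ to $y$ *singular* if its endpoint $y$ is more than $\lambda^2$ times as likely from $x$ as from $x'_a$. As above, (4) shows that a leg is singular with probability $o(1)$, uniformly in $x$. Call a walk or loop *regular* if it is tame and has no singular leg. Then
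$$\mathbb P(X'\text{ is not regular})\le\eta+o(1).\tag{8}$$

In the analogue of (6) for regular loops, bound each inner factor by $\lambda^2T'(x'_{a_i};x_{i+1},s_i)$. The starting point of an inner leg then occurs only in the preceding outer factor. Sum over these points using (4), and then over the remaining points. This gives
$$\int\mathbf 1_{\{\ell\text{ regular},\ \ell\cap H\ne\emptyset\}}\,(1-w(\ell))\,m_{D'_n}(d\ell)\le\lambda^{3k_0}\Lambda+o(1).\tag{9}$$

*Step 5: chronological attachment.* Build $X'$ from $\gamma'_n$ and an independent loop soup as in Lemma 3. Suppose that $\gamma'_n$ is far. Then it lies in $C_1$, so every loop is inserted at a point of $C_1$. Hence **the inner legs of $X'$ are exactly the inner legs of the attached loops**, counted with multiplicity.

It follows that $w(X')$ is the product of $w(\ell)$ over the attached loops. It also follows that all attached loops are regular whenever $X'$ is regular. Thus
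$$\mathbb E[w(X');X'\text{ tame}]+\mathbb P(X'\text{ is not regular})\ \ge\ \mathbb E\Big[\mathbf 1_{\rm far}\prod_{\ell\text{ attached and regular}}w(\ell)\Big].\tag{10}$$

Condition on a far $\gamma'_n$, and let $m$ be the $m_{D_n}$-mass of the loops meeting $A_n$ and $F_n$. By the Poisson exponential formula, together with (3), (7) and (9), the conditional expectation of the product in (10) is at least
$$e^{-(1+\eta)m}-o(1)\ \ge\ e^{-m}-\eta-o(1).$$
The errors are uniform because $H$ takes finitely many values. So the right side of (10) is at least $\mathbb E\,\kappa_{D_n}(A_n,F_n)-\eta-o(1)$. With (5) and (8), we conclude that
$$\mathbb P(X\cap A_n=\emptyset)\ge\mathbb E\,\kappa_{D_n}(A_n,F_n)-3\eta-o(1).\qquad∎$$

## 5. Proof of Theorem 1

**(a)** Let $\gamma$ and $\gamma'$ be subsequential limits for two admissible sequences, which may be two subsequences of the same one. After reindexing, assume that $\gamma_n\to\gamma$ and $\gamma'_n\to\gamma'$ as in Corollary 8(ii). For $y\in D$ put
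$$u_\gamma(y)=\mathbb P_y(W[0,\tau_D]\cap\gamma=\emptyset).$$
The endpoint of $\gamma$ is polar, so it can be ignored here.

Fix $y^1,\dots,y^k\in D$, with repetitions allowed, and vertices $y^i_n\to y^i$ in $V_n$. Let $\Phi_n(F)$ be the product of the probabilities that walks from the $y^i_n$ avoid $F$ before leaving $D_n$. Let $A_n$ be an independent probe from Lemma 4. By Proposition 9, identity (2) and the symmetry of $\kappa$,
$$\mathbb E\Phi_n(F_n)=\mathbb E\kappa_{D_n}(A_n,F_n)\le\mathbb P(X\cap A_n=\emptyset)+o(1)=\mathbb E\Phi_n(\gamma_n\cap D_n)+o(1).$$

Convergence of the stopped walks gives, almost surely,
$$\liminf_n\Phi_n(F_n)\ge\prod_i\mathbb P_{y^i}\big(\operatorname{dist}(W[0,\tau_D],\gamma')>\varepsilon\big).$$
Since $D_n\setminus\gamma_n$ approximates $D\setminus\gamma$, exit points from these sets converge in law. If the limiting exit point lies in $D$, the walk has hit $\gamma_n\cap D_n$, by (D1). Therefore
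$$\limsup_n\Phi_n(\gamma_n\cap D_n)\le\prod_iu_\gamma(y^i).$$
Let $n\to\infty$ and then $\varepsilon\downarrow0$. We obtain
$$\mathbb E\prod_iu_{\gamma'}(y^i)\le\mathbb E\prod_iu_\gamma(y^i).$$
Exchanging the two sequences gives equality. So the $[0,1]$-valued families $(u_\gamma(y))$ and $(u_{\gamma'}(y))$, indexed by $y\in D\cap\mathbb Q^3$, have the same mixed moments and hence the same law.

It remains to recover $\gamma$ from $u_\gamma$. An arc does not separate $\mathbb R^3$, so $u_\gamma$ is positive on $D\setminus\gamma$, where it is also continuous. On the other hand, (D2) for $D_n\setminus\gamma_n$ passes to the limit and shows that $u_\gamma(y)\to0$ as $y$ tends to any point of $\gamma\cap D$. Thus, for each closed ball $B\subset D$,
$$B\cap\gamma=\emptyset\iff\inf_{B\cap\mathbb Q^3}u_\gamma>0 .$$
These events determine the trace of $\gamma$. A simple curve from $o$ is determined by its trace, and measurably so by the Lusin–Souslin theorem. Hence $\gamma$ and $\gamma'$ have the same law. With Corollary 8(i), this proves (a).

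**(b)** Suppose that the first $j-1$ branches converge. Their limits lie in Brownian traces started at other points, so they almost surely avoid $o^j$. By Corollary 8(ii), along a further subsequence of any given subsequence, the slit discrete domains almost surely approximate $D\setminus\bigcup_{i<j}\gamma^i$. Apply (a) to the conditional law of $\gamma^j_n$ and use bounded convergence.

**The converse.** Let $x_n\to x$ and $|x_n-y_n|\le r$. Run the walk from $y_n$ until it leaves $B(x,2r)$. By compactness, it suffices to treat a second starting point that converges to some $y\in\partial B(x,2r)$.

Take $D=B(x,4r)$. The second limiting branch ends inside $D$ with probability $q=1-\mathbb Eu_{\gamma^1}(y)$. This is positive, because Brownian motion can reach the region near $\gamma^1$ where $u_{\gamma^1}$ is small. Similarities preserve admissibility, so by (a) $q$ does not depend on $x,y,r$.

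If the second discrete branch ends inside $D$, the two walks have intersected there. So (B) holds with $c=q$ and $K=5$. ∎

## 6. Random environments

A quenched invariance principle controls only typical starting points. We first show that this is enough.

**Lemma 10.** *Consider a sequence of chains and sets $\Gamma'_n\subset\Gamma_n\subset V_n$ such that:*

1. *(A) and (B) hold for starting points in $\Gamma_n$;*
2. *$\Gamma'_n$ becomes dense in every bounded region;*
3. *for all $\delta,R>0$, uniformly over starting points in $\Gamma'_n\cap B(0,R)$, with probability tending to $1$ the walk leaves $B(0,R)$, and until then each of its segments of diameter at least $\delta$ visits $\Gamma_n$.*

*Then the conclusions of Theorem 1(a) and (b) hold for starting points in $\Gamma'_n$, for $D$ satisfying the exterior cone condition, and for $D_n=V_n\cap D$.*

*Proof.* Choose $\delta_n\to0$ and $R_n\to\infty$ so slowly that the following hold. In $B(0,R_n)$, steps are shorter than $\delta_n$ and $\Gamma'_n$ is $\delta_n$-dense. The failure probability in condition 3, with parameters $(\delta_n,R_n)$, is at most $\delta_n^2$.

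Call $x\in V_n\cap B(0,R_n/2)$ a *trap* if, with probability greater than $\delta_n$, the walk from $x$ fails to reach $\Gamma_n$ before leaving $B(x,2\delta_n)$. By the strong Markov property, a walk from $\Gamma'_n$ meets a trap before leaving $B(0,R_n)$ with probability at most $\delta_n$. From non-traps, (A) and (B) hold, with a larger $K$, by first running the walks to $\Gamma_n$.

Modify the chain so that from a trap it jumps to a nearest point of $\Gamma'_n$. From any starting point, with probability $1-o(1)$, at most one such redirected jump occurs before leaving $B(0,R_n)$. From $\Gamma'_n$, with probability $1-o(1)$, none occurs. It therefore suffices to show that the modified chains are admissible.

For (A), divide the path into successive exits from balls of a fixed radius $\delta$ centred at its current position. Give each such move an auxiliary displacement: that of an original walk, coupled to agree with the modified walk until it meets a trap. If the move starts at a trap, use an independent uniform vector of length $\delta$ instead.

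For each $N$, the first $N$ auxiliary displacements converge to independent uniform vectors of length $\delta$. With high probability they differ from the true displacements in at most one move. So these $N$ moves can be coupled with Brownian motion to within $O(\delta)$ as curves. Taking $\delta$ small and then $N$ large proves (A).

For (B), make three successive attempts as in Lemma 6(i). Couple each with an auxiliary attempt by original walks, and declare the auxiliary attempt successful if either walk starts at a trap. All three auxiliary attempts succeed with probability at least $c^3-o(1)$. With high probability at most two attempts contain a redirected jump. The remaining attempt then gives a true intersection. ∎

Now let $(V,\mathsf c)$ be a random connected network. Here $V\subset\mathbb R^3$ is nonempty and locally finite, and the conductances are symmetric. Assume that its law is stationary and ergodic under $\mathbb Z^3$. Put $\mu(x)=\sum_y\mathsf c(x,y)$; the walk has kernel $\mathsf c(x,y)/\mu(x)$. We make three assumptions.

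**(N1)** We have $\mathbb E\sum_{x\in V\cap[0,1)^3}\sum_y\mathsf c(x,y)(1+|x-y|^2)<\infty$. Almost surely, edges with an endpoint in $B(0,\rho)$ have length $o(\rho)$.

**(N2)** Almost surely, from every vertex, $n^{-1}X_{\lfloor n^2t\rfloor}$ converges in law to $\sigma W_t$, for a constant $\sigma>0$.

**(N3)** For $z\in\mathbb Z^3$, there are translation-equivariant choices of a vertex $\phi(z)$ and of a finite edge set $E(z)$ connecting $\phi(z)$ to each $\phi(z+e_i)$, $i=1,2,3$, such that
$$\mathbb ER(0)^3<\infty,\qquad\mathbb E\,a(0)<\infty .$$
Here $R(z)$ is the radius of the smallest closed ball about $z$ containing $\phi(z)$ and $E(z)$, and
$$a(z)=\sum_{e\in E(z)}\frac{N(e)}{\mathsf c(e)},\qquad N(e)=\#\{z:e\in E(z)\}.$$

**Theorem 11.** *Under (N1)–(N3), the conclusions of Theorem 2 hold.*

Let $\mathbb P^*$ be the law of the network with a distinguished vertex $x\in[0,1)^3$, weighted by $\mu(x)$. Call $\mathbb P^*(x\in\Gamma)$ the *density* of an equivariant vertex set $\Gamma$.

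The environment seen from the walk, modulo $\mathbb Z^3$, is reversible under $\mathbb P^*$. It is ergodic: an invariant function is constant along edges, so it is a translation-invariant function of the network. Thus, almost surely and from every vertex, the fraction of time that the walk spends in $\Gamma$ tends to the density of $\Gamma$.

**Lemma 12.** *There are a constant $c>0$ and an almost surely finite equivariant function $\rho_0$ on $V$ with the following property. If $\rho\ge\max(\rho_0(x),\rho_0(y),|x-y|)$, then independent walks from $x$ and $y$ intersect before leaving $B(x,11\rho)$ with probability at least $c$.*

*Proof.* All constants below are deterministic. For $f:V\to\mathbb R$ put $\tilde f=f\circ\phi$ and
$$\mathcal E(f)=\sum_e\mathsf c(e)(\nabla_ef)^2,\qquad b_f(z)=\sum_{e\in E(z)}\frac{\mathsf c(e)(\nabla_ef)^2}{N(e)} .$$
Then $\sum_zb_f(z)\le\mathcal E(f)$ and $|\tilde f(z+e_i)-\tilde f(z)|^2\le a(z)b_f(z)$. Write $\langle\cdot\rangle_Q$ for the average over a lattice box $Q$ with sides of order $l$. The $\ell^1$ Poincaré inequality and Cauchy–Schwarz give
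$$\big\langle|\tilde f-\langle\tilde f\rangle_Q|\big\rangle_Q\le Cl\,\langle a\rangle_Q^{1/2}\langle b_f\rangle_Q^{1/2}.\tag{11}$$

Let $Q_j(z)=\{z'\in\mathbb Z^3:\|z'-z\|_\infty<2^j\}$ for $j\ge0$. Let $S$ be the set of $z$ at which $\sup_j\langle a\rangle_{Q_j(z)}$, $\mu(\phi(z))$ and $R(z)$ are all at most $M$. By the ergodic theorem we can fix $M$ with $\mathbb P(0\in S)>0$.

*Upper bound for the Green function.* Let $f$ have finite support. Then so does $\tilde f$, since $R(z)=o(|z|)$ by Borel–Cantelli. Put $f_j(z)=\langle\tilde f\rangle_{Q_j(z)}$. By (11), for $z\in S$,
$$|f_{j-1}(z)-f_j(z)|\le C2^j\langle b_f\rangle_{Q_j(z)}^{1/2}.$$
Summing over the scales below $j$, and then over those above $j$, gives
$$\|\tilde f-f_j\|_{\ell^2(S)}\le C2^j\mathcal E(f)^{1/2},\qquad\sup_S|f_j|\le C2^{-j/2}\mathcal E(f)^{1/2}.$$
Choose the least $j\ge0$ for which the second bound is at most $1/2$. Chebyshev's inequality then yields $\#\{z\in S:\tilde f(z)\ge1\}\le C\mathcal E(f)^3$. (If $j=0$, this set is empty.)

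For a finite set $U$, let $g(v,v')=G_U(v,v')/\mu(v')$, which is symmetric. The function $f=\min(g(v,\cdot)/t,1)$ satisfies $\mathcal E(f)\le\mathcal E(g(v,\cdot),f)/t\le1/t$. So, for every vertex $v$ and every finite $T\subset S$,
$$\#\{z\in S:g(v,\phi(z))\ge t\}\le Ct^{-3},\qquad\sum_{z\in T}g(v,\phi(z))^2\le C|T|^{1/3}.\tag{12}$$
The second bound follows from the first by ordering the terms.

*Lower bound for the Green function.* By the ergodic theorems and (N1)–(N3), there is a finite equivariant $\rho_0(x)\ge M+1$ such that, for $\rho\ge\rho_0(x)$:

- $|S\cap B(x,\rho)|\ge c\rho^3$;
- $R(z)\le\rho$ for $z\in B(x,6\rho)$, and $\sum_{z\in B(x,6\rho)}a(z)\le C\rho^3$;
- $\sum_{v\in B(x,9\rho)}\sum_{v'}\mathsf c(v,v')|v-v'|^2\le C\rho^3$;
- the walk from $x$ makes on average at least $c\rho^2$ visits to $\phi(S)$ before leaving $B(x,\rho)$.

Let $U\supset V\cap B(x,10\rho)$ be finite. The last property gives $\sum_{z\in S\cap B(x,2\rho)}g(x,\phi(z))\ge c\rho^2$. With (12) and Cauchy–Schwarz, it follows that $g(x,\phi(z))\ge c/\rho$ for at least $c\rho^3$ points $z\in B(x,2\rho)$.

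We spread this bound using Moser's logarithmic estimate. Let $u=g(x,\cdot)+t$ with $t>0$. Let $\psi$ be $\rho^{-1}$-Lipschitz, equal to $1$ on $B(x,8\rho)$ and to $0$ outside $B(x,9\rho)$. Then
$$0\le\mathcal E(u,\psi^2/u)=\mathcal E(\psi)-\sum_{e=vv'}\mathsf c(e)\,u(v)u(v')\big(\nabla_e(\psi/u)\big)^2 .$$
We have $\mathcal E(\psi)\le C\rho$, and $(s-s')^2/(ss')\ge(\log s-\log s')^2$ for $s,s'>0$. So the energy of $\log u$ on the edges inside $B(x,8\rho)$ is at most $C\rho$.

By (11), the function $\log u\circ\phi$ has mean oscillation at most $C$ on $Q=\{z:\|z-x\|_\infty\le3\rho\}$. It is at least $\log(c/\rho)$ on a fixed positive fraction of $Q$. Apply Markov's inequality and let $t\downarrow0$. For each $\eta>0$ we obtain $c_\eta>0$ such that
$$g(x,\phi(z))\ge c_\eta/\rho\quad\text{for all but }\eta\rho^3\text{ points }z\in Q.\tag{13}$$

*Second moment.* Take $U=V\cap B(x,11\rho)$. Apply (12) and (13) to both $x$ and $y$. There is a set $T\subset S\cap B(x,\rho)$ with $|T|\ge c\rho^3$ on which $g(x,\phi(\cdot))$ and $g(y,\phi(\cdot))$ both lie in $[c/\rho,C/\rho]$.

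For each of the two walks, let $\ell(v)$ be its number of visits to $v$ before $\tau_U$, divided by $\mu(v)$. For $v,v'\in\phi(T)$, the Markov property gives $\mathbb E\,\ell(v)\ell(v')\le C\rho^{-1}g(v,v')$. Put $I=\sum_{z\in T}\ell_X(\phi(z))\,\ell_Y(\phi(z))$. By (12),
$$\mathbb EI\ge c\rho,\qquad\mathbb EI^2\le C\rho^{-2}\sum_{z,z'\in T}g(\phi(z),\phi(z'))^2\le C\rho^2 .$$
Hence $\mathbb P(I>0)\ge c$. ∎

*Proof of Theorem 11.* Apply Egorov's theorem under $\mathbb P^*$. It gives an equivariant set $\Gamma$, of density as close to $1$ as we wish, on which $\rho_0$ is bounded and the convergence in (N2), recentred at the starting vertex, is uniform. With Lemma 12, this gives condition 1 of Lemma 10 for $\Gamma_n=n^{-1}\Gamma$.

From any fixed vertex $x$, the walk visits $\Gamma$ with positive limiting frequency. So for each $T$, the longest gap between visits up to time $Tn^2$ is $o(n^2)$. Combine this with (N2). For all $\delta,R$, with probability tending to $1$, the walk leaves $B(x,2Rn)$, and until then each of its segments of diameter at least $\delta n$ visits $\Gamma$.

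A second application of Egorov's theorem makes this uniform, for each rational $\delta$ and $R$, on an equivariant set $\Gamma'\subset\Gamma$ of nearly the same density. The sets $\Gamma_n'=n^{-1}\Gamma'$ become dense by the spatial ergodic theorem. Thus Lemma 10 applies almost surely.

Choose such sets $\Gamma'^{(m)}$ with density at least $1-2^{-m}$. By Borel–Cantelli, almost surely every vertex belongs to all but finitely many of them. This proves the first assertion of Theorem 2. By stationarity, the probability that the vertices nearest to $no^1,\dots,no^k$ all lie in $\Gamma'^{(m)}$ tends to $1$ as $m\to\infty$, uniformly in $n$. This proves the second. ∎

*Proof of Theorem 2.* We verify (N1)–(N3). Note first that
$$a(0)\le\Big(\sum_{e\in E(0)}\mathsf c(e)^{-1}\Big)\cdot\#\{z:|z|\le R(0)+R(z)\}.$$
The second factor is at most $C(1+R(0))^3+\#\{z:R(z)\ge|z|/2\}$. So (N3) holds whenever $R(0)$ and the first factor have all moments.

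*Cases 1 and 2.* Condition (N1) is immediate. Condition (N2) is the quenched invariance principle of Berger–Biskup [BB] and Mathieu–Piatnitski [MP] in case 1, and of Andres–Barlow–Deuschel–Hambly [ABDH] in case 2.

Choose $t>0$ with $\mathbb P(\mathsf c\ge t)>p_c$, and consider the infinite cluster of edges with $\mathsf c\ge t$. Let $\phi(z)$ be its vertex nearest to $z$. Let $E(z)$ be the union of shortest paths in it from $\phi(z)$ to the $\phi(z+e_i)$. Break ties lexicographically.

The distance from a point to this cluster has an exponential tail. By Antal and Pisztora [AP], the probability that $x$ and $y$ lie in the cluster at graph distance greater than $s$ is at most $Ce^{-cs}$ for $s\ge C|x-y|$. Hence $R(0)$ and $|E(0)|$ have all moments, and (N3) follows.

*Case 3.* A Delaunay edge of length at least $s$ at a point requires an empty ball of diameter $s$ with that point on its boundary. This has probability at most $Ce^{-cs^3}$, which gives (N1).

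Rousselle [R] proves the quenched invariance principle, with nondegenerate isotropic limit, for the variable-speed walk. Since the mean degree is finite, its number of jumps grows linearly by the ergodic theorem. This gives (N2).

Let $\phi(z)$ be the Poisson point nearest to $z$. Let $E(z)$ consist of the edges dual to the Voronoi faces crossed by the three segments $[z,z+e_i]$. All their endpoints lie within $|\phi(z)-z|+2$ of $z$. Since Voronoi cells are convex, $|E(z)|$ is at most three times the number of Poisson points in that ball. So $R(0)$ and $|E(0)|$ have all moments, and (N3) follows. ∎

**Remark.** If the limit in (N2) has a general nondegenerate covariance $\Sigma$, the same proof applies after the linear map $\Sigma^{-1/2}$, which preserves (B). Up to this map, Theorem 11 therefore covers every connected, locally finite periodic network in $\mathbb R^3$. By the invariance principle of Bella and Schäffner [BeS], it also covers stationary ergodic conductances on $\mathbb Z^3$ with $\mathbb E\mathsf c^p+\mathbb E\mathsf c^{-q}<\infty$, where $p,q>1$ and $1/p+1/q<1$.
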